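# The slow bond problem: an essential singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric simple exclusion process (TASEP) on $\mathbb Z$ with one bond of rate $1-\varepsilon$. The maximal current is known to drop below $1/4$ for every $\varepsilon>0$, by less than any power of $\varepsilon$. We prove that the drop is at most $e^{-c/\varepsilon}$, which is the predicted order. In the equivalent last-passage model, we show that over $n\le e^{c/\varepsilon}$ rows the reinforced diagonal changes all passage times by $O(\varepsilon n^{1/3})$. The directed landscape limit therefore persists for $\varepsilon$ up to order $1/\log n$. The proof compares passage profiles near the diagonal with jointly stationary profiles. We do not prove the matching lower bound on the drop.

## 1. Introduction

### 1.1. Overview

Janowsky and Lebowitz [14] asked how one slow bond affects the macroscopic current of TASEP. Seppäläinen [18] expressed this current through last-passage percolation with a reinforced diagonal. Renormalization arguments for a polymer near a defect line predict a localization length exponential in the inverse defect strength [2, 19]. From series expansions, Costin, Lebowitz, Speer, and Troiani [8] predicted that a bond of rate $1-\varepsilon$ lowers the current by about $e^{-a/\varepsilon}$.

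Basu, Sidoravicius, and Sly [4] proved that the drop is positive for every $\varepsilon>0$. Sarkar, Sly, and Zhang [17] proved that it is $o(\varepsilon^k)$ for every $k$. To our knowledge, this was the best upper bound.

The scale $e^{c/\varepsilon}$ has a simple explanation. A geodesic of length $n$ visits the diagonal about $n^{1/3}$ times and so gains about $\varepsilon n^{1/3}$. At each dyadic scale it has a near tie with probability of order $\varepsilon$, and switching at these ties increases the gain by a further fraction of order $\varepsilon$. The perturbation should thus remain small until $\varepsilon\log n$ is of order one. A proof must estimate near ties at every scale with only a constant loss.

Our starting point is Chen's work on half-space polynuclear growth [7]. It constructs jointly stationary profiles driven by a common environment. It also uses path crossing against stationary profiles to control the wall, where the exact formula degenerates. We combine these two ingredients at a defect line, where no exact formula is known.

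### 1.2. Model and setting

Particles on $\mathbb Z$ jump to the right at rate one, subject to exclusion, except that jumps from $0$ to $1$ have rate $1-\varepsilon$. Let $J(\varepsilon)$ be the long-time current through this bond from the step initial condition. This is the maximal current, and $J(0)=1/4$. Throughout, $\varepsilon\le 1/2$.

Let $(\omega_v)_{v\in\mathbb Z^2}$ be independent exponential variables of mean one. Put $\omega^\varepsilon_v=\omega_v/(1-\varepsilon)$ on the diagonal and $\omega_v^\varepsilon=\omega_v$ elsewhere. Write $T(\mathbf a,\mathbf b)$ and $T^\varepsilon(\mathbf a,\mathbf b)$ for the corresponding maximal weights of up-right paths from $\mathbf a$ to $\mathbf b$, with both endpoints included. By [18],
$$
\frac1{J(\varepsilon)}=\lim_{n\to\infty}\frac1n\,T^\varepsilon\big((1,1),(n,n)\big). \tag{1.1}
$$

**Definition 1.1 (Maximal gain).** For a finite interval $I\subset\mathbb Z$ of rows, set
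$$
D(I)=\sup\{T^\varepsilon(\mathbf a,\mathbf b)-T(\mathbf a,\mathbf b):\ \mathbf a\le\mathbf b,\ \text{both in }\mathbb Z\times I\},\qquad D_n=D((0,n]).
$$

### 1.3. Main results

**Theorem 1.2 (Essential singularity).** *There are $c,\varepsilon_0>0$ such that*
$$
0<\tfrac14-J(\varepsilon)\le e^{-c/\varepsilon},\qquad 0<\varepsilon\le\varepsilon_0 .
$$

The strict inequality is the theorem of [4]. The upper bound follows from the next estimate, in which $\|\cdot\|_{16}$ is the $L^{16}$ norm.

**Theorem 1.3 (Linear response on exponential scales).** *There are $C,c,\varepsilon_0>0$ such that*
$$
\|D_n\|_{16}\le C\varepsilon n^{1/3},\qquad 0<\varepsilon\le\varepsilon_0,\quad 1\le n\le e^{c/\varepsilon}.
$$

**Corollary 1.4 (KPZ universality with a weak defect).** *With $c$ as in Theorem 1.3, let $\varepsilon_n\le c/(2\log n)$. Under KPZ scaling at size $n$, the field $T^{\varepsilon_n}$ has the same directed landscape limit as $T$.*

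### 1.4. Proof strategy and organization

Section 2 traps passage profiles between two jointly stationary profiles. Their joint law is due to Fan and Seppäläinen [12]. Its use for local agreement of profiles follows Balázs, Busani, and Seppäläinen [1]. We also exclude good paths that run close to a geodesic without meeting it. That argument adapts the conditioning method of [4]; related estimates appear in [13].

Section 3 bounds the gain from excursions off one fixed geodesic. The decomposition into excursions is in the spirit of [17]. We attribute each irregularity to one half of the excursion and produce the near tie with randomness from the other half. This avoids logarithmic losses.

Section 4 reduces arbitrary endpoints to finitely many geodesics and so bounds $\mathbb E D_n$. Rosenthal's inequality turns this into a bound on $\|D_n\|_{16}$, which closes an induction over scales.

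Constants $C,c$ are absolute unless indicated. *Dyadic* means an integer power of two.

## 2. Stationary comparison

### 2.1. Row coordinates and passage estimates

**Lemma 2.1.** *The gain $D(I)$ is a function of the weights in $I\times I$, and its law depends only on $|I|$. It increases with $I$ and is subadditive over adjacent intervals. Moreover, $\|D_n\|_{16}\le C\varepsilon n$.*

*Proof.* If a perturbed geodesic avoids the diagonal, its endpoints have zero gain. Otherwise, replace its portion between the first and last diagonal visits by an unperturbed geodesic. This shows that the supremum may be restricted to diagonal endpoints. Cutting a perturbed geodesic between two rows gives subadditivity. Finally, $D_n\le2\varepsilon\sum_{j=1}^n\omega_{(j,j)}$. ∎

Our induction hypothesis will be
$$
\mathrm H(n,b):\qquad \|D_m\|_{16}\le b\,m^{1/3}\quad\text{for all }m\le n .
$$

We use rows as time. A path has *position* $\gamma(j)=i-j$ at time $j$ if it passes from row $j$ to row $j+1$ in column $i$. A path *crossing* $(s,t]$ runs from $(\gamma(s)+s,s+1)$ to $(\gamma(t)+t,t)$. Its centered weight is
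$$
w(\gamma)=\sum_{v\in\gamma}\omega_v-4(t-s)-2\big(\gamma(t)-\gamma(s)\big),
$$
and $w^\varepsilon$ is defined likewise. These weights add under concatenation. Let $L_{s,t}(x,y)$ be the maximum of $w$ over paths from position $x$ at time $s$ to position $y$ at time $t$, with $\max\varnothing=-\infty$. Then
$$
w^\varepsilon(\gamma)\le L_{s,t}(\gamma(s),\gamma(t))+D((s,t]). \tag{2.1}
$$
A path through $(j,j)$ has $\gamma(j-1)\le1$ and $\gamma(j)\ge0$.

Put $\psi_r(y)=\min\{y^2/r,|y|\}$ and $\langle x\rangle_r=r^{1/6}|x|^{1/4}$. We use three known results about the unperturbed model.

**(P1)** By [15, Theorem 2], the passage time across an $m\times n$ rectangle, $m\ge n$, exceeds $(\sqrt m+\sqrt n)^2+zm^{1/2}n^{-1/6}$ with probability at most $Ce^{-cz}$. In our centering this implies, for all $y$ and $z\ge0$,
$$
\mathbb P\big(L_{0,t}(0,y)\ge zt^{1/3}-c\psi_t(y)\big)\le Ce^{-c\sqrt z}.
$$

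**(P2)** Fix $A\ge1$. For all large $r$,
$$
\mathbb P\big(\inf L_{s,t}(x,y)\le-zr^{1/3}\big)\le C_Ae^{-c_Az},
$$
where the infimum is over $|s|,|t|\le Ar$, $t-s\ge r$, and $|x|,|y|\le Ar^{2/3}$. This is [3, Theorems 4.1 and 4.2(i)], applied to finitely many parallelograms.

**(P3)** The field $n^{-1/3}L_{\lfloor ns\rfloor,\lfloor nt\rfloor}(\lfloor n^{2/3}x\rfloor,\lfloor n^{2/3}y\rfloor)$ converges in law, uniformly on compact subsets of $\{s<t\}$, to a continuous field $\mathcal L$ [11]. Up to fixed scale factors, $\mathcal L$ is the directed landscape of [9]. Each value $\mathcal L_{0,1}(0,y)$ is a fixed positive multiple of a GUE Tracy–Widom variable, minus a positive multiple of $y^2$. In particular, its mean is negative, uniformly in $y$.

**Lemma 2.2 (Regularity in a slab).** *Let $r$ be large and let $I=(t_0,t_1]$ have at most $16r$ rows. There is a function $Z=Z(I,r)\ge1$ of the weights in these rows, with $\mathbb P(Z>k)\le Ce^{-c\sqrt k}$, such that for all $t_0\le s<t\le t_1$ and all $x,y$,*
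$$
L_{s,t}(x,y)\le Zr^{1/3}+\langle x\rangle_r+\langle y\rangle_r-c\psi_r(y-x), \tag{2.2}
$$
$$
L_{s,t}(x,x)\ge-Zr^{1/3}-\langle x\rangle_r\qquad\text{if }t-s\ge r. \tag{2.3}
$$

*Proof.* Let $Z\ge1$ be the least number for which both inequalities hold. Put $x_m=\lfloor mr^{2/3}\rfloor$. For $|x-x_m|,|y-x_{m'}|\le r^{2/3}$, superadditivity gives
$$
L_{s,t}(x,y)\le L_{t_0-r,t_1+r}(x_m,x_{m'})-L_{t_0-r,s}(x_m,x)-L_{t,t_1+r}(y,x_{m'}).
$$
Apply (P1) to the first term and (P2) to the others. The probability that $L_{s,t}(x,y)>zr^{1/3}-c\psi_r(y-x)$ for some such $s,t,x,y$ is at most $Ce^{-c\sqrt z}$. Take $z=k+\frac12(|m|^{1/4}+|m'|^{1/4})$ and sum over $m,m'$. The same union bound with (P2) treats (2.3). ∎

### 2.2. Jointly stationary profiles

Fix $0<\lambda\le1/2$. Let $(\alpha_x)$ and $(\beta_x)$ be independent i.i.d. exponential sequences with means $2-\lambda$ and $2+\lambda$. Let $Q$ be the stationary solution of $Q_x=\alpha_x+(Q_{x-1}-\beta_x)_+$. Define $h^\pm$, up to constants, by
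$$
h^-(x)-h^-(x-1)=\alpha_x-2,\qquad h^+(x)-h^+(x-1)=\alpha_x+(\beta_x-Q_{x-1})_+-2 .
$$
Start these profiles at time $s_0$, independently of $\omega$, and evolve them in the common environment:
$$
h_t^\pm(x)=\max_z\{h^\pm(z)+L_{s_0,t}(z,x)\}.
$$

We use two facts from [12]. First, the joint law of the increments of $(h_t^-,h_t^+)$ does not depend on $t$. Second, Burke's theorem holds: the increments of $h^+$ are i.i.d. with the law of $\beta_0-2$, and those up to $x$ are independent of $Q_x$. The variable $Q_x$ is exponential with rate $(2-\lambda)^{-1}-(2+\lambda)^{-1}\le\lambda$.

**Lemma 2.3 (Independence around a window).** *Fix $t\ge s_0$ and an integer $y\ge1$. The following three collections are independent:*

1. *the increments of $h_t^+$ to the left of $-y$;*
2. *the increments of $h_t^-$ to the right of $y$;*
3. *the increments of both profiles in $[-y,y]$.*

*The increments of the two profiles differ somewhere in $[-y,y]$ with probability at most $C\lambda\sqrt y$.*

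*Proof.* Take $t=s_0$. The first collection is independent of $Q_{-y}$ and of $(\alpha_x,\beta_x)_{x>-y}$. The second is a function of $(\alpha_x)_{x>y}$. The third is a function of $Q_{-y}$ and $(\alpha_x,\beta_x)_{-y<x\le y}$.

A discrepancy in the window requires
$$
Q_{-y}<\max_{-y<x\le y}\Big\{\beta_x+\sum_{-y<i<x}(\beta_i-\alpha_i)\Big\}.
$$
This has probability at most $C\lambda(\sqrt y+\lambda y)$. The claim follows if $\lambda\sqrt y\le1$, and it is trivial otherwise. ∎

Rotating the lattice by $180^\circ$ gives backward profiles $\hat h_t^\pm$, started independently at a time $s_1$. We label them so that $\hat h^\pm_t$ has drift $\pm\lambda$. Thus the increments of $\hat h_t^-$ are distributed as $2-\beta_0$, and those of $\hat h_t^+$ as $2-\alpha_0$. Lemma 2.3 holds verbatim for $\hat h^\pm_t$. The profiles $h_t^\pm$ use only rows up to $t$, and $\hat h_t^\pm$ use only later rows.

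A *quadruple* is $\mathbf q=(a,\xi;a',\xi')$ with $0\le a<a'\le1$. At scale $\ell$, put
$$
(s_0,x_0)=(\lfloor a\ell\rfloor,\lfloor\xi\ell^{2/3}\rfloor),\qquad (s_1,x_1)=(\lfloor a'\ell\rfloor,\lfloor\xi'\ell^{2/3}\rfloor).
$$
Let $\pi=\pi_{\mathbf q}$ be the unperturbed geodesic between these points, and set
$$
F_t(x)=L_{s_0,t}(x_0,x),\qquad \hat F_t(x)=L_{t,s_1}(x,x_1).
$$
Given $\eta>0$, the *core* is the time interval $[s_0+\eta\ell/4,\ s_1-\eta\ell/4]$.

Take $\lambda=M\ell^{-1/3}$ and $W=\lfloor\mathsf w\ell^{2/3}\rfloor$, where $M\ge1$ and $\mathsf w\ge3$. Let $\mathcal S=\mathcal S_{\mathbf q}$ be the event that the following both hold.

- $|\pi(t)|\le W$ for all $t$.
- For every $t$ in the core, each increment of $F_t$ in $[-W,W]$ lies between those of $h_t^-$ and $h_t^+$, and each increment of $\hat F_t$ lies between those of $\hat h_t^-$ and $\hat h_t^+$.

**Lemma 2.4 (Comparison at all times).** *Fix $\mathbf q$ and $\eta,\delta>0$. If $\mathsf w$ is large, and then $M$ is large, we have $\mathbb P(\mathcal S)\ge1-\delta$ for all large $\ell$.*

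*Proof.* By (P2) and (2.2) with $r=\ell$, the variable $\ell^{-2/3}\max_t|\pi(t)|$ is tight. This fixes $\mathsf w$.

Normalize $h^+(x_0)=0$. The supremum of $h^+$ over $z\le x_0$ has mean at most $C/\lambda\le C\ell^{1/3}$. By (2.2), starting points $z\le x_0$ therefore contribute at most $O_{\mathbb P}(\ell^{1/3})$ to $h_t^+(x)$. By (P2), the starting point $x_0+\lfloor\ell^{2/3}\rfloor$ contributes at least $(M-O_{\mathbb P}(1))\ell^{1/3}$. Both bounds are uniform over $t$ in the core and $|x|\le W$, and their tightness is uniform in $M$ once $\ell$ is large.

For large $M$, with high probability, every maximizing starting point $z$ thus exceeds $x_0$. For $x<x'$, path crossing then gives
$$
h_t^+(x')-h_t^+(x)\ge L_{s_0,t}(z,x')-L_{s_0,t}(z,x)\ge F_t(x')-F_t(x),
$$
where $z$ is the maximizer for $x$. The other three comparisons are proved in the same way. ∎

### 2.3. A ballot estimate

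**Lemma 2.5.** *Let $S$ be a random walk with steps distributed as $\alpha_0-\beta_0$. There is $c_0\in(0,1]$ such that, for $k,r\ge1$,*
$$
\mathbb P\big(S_j\le kr^{1/3}+2\langle j\rangle_r\ \text{ for all }j\le c_0\lambda^{-2}\big)\le Ck\lambda r^{1/3}.
$$

*Proof.* Put $N=\lfloor c_0\lambda^{-2}\rfloor$; we may assume $N\ge1$. The walk $\tilde S_j=S_j+2\lambda j$ is centered. Let $\nu$ be its first passage above $g(j)=kr^{1/3}+2\langle j\rangle_r+2\lambda j$. The overshoot is exponential with mean at most two. Optional stopping and the Harris inequality give
$$
\mathbb E g(\nu\wedge n)+2\ \ge\ \mathbb E\big[(\tilde S_n)_-;\ \nu>n\big]\ \ge\ c\sqrt n\,\mathbb P(\nu>n).
$$
Let $U=\max_{1\le n\le N}\sqrt n\,\mathbb P(\nu>n)$. Summation by parts yields, for any $j_0\ge1$,
$$
U\le C\big(kr^{1/3}+r^{1/6}j_0^{1/4}\big)+CU\big(r^{1/6}j_0^{-1/4}+\lambda\sqrt N\big).
$$
Choose $j_0$ to be a large multiple of $r^{2/3}$, and choose $c_0$ small. Then $U\le Ckr^{1/3}$, as required. ∎

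### 2.4. Slender excursions

For dyadic $r,k\ge1$, put $\rho_k=\max\{1,r/k^3\}$. Let $I=(t,t+r]\subset(t_0,t_1]$. The *$k$-grid* of $I$ consists of the times $t+j\rho_k$ in $[t,t+r]$.

Given a path $\pi$ crossing $(t_0,t_1]$, let $\mathrm{Sl}_k(I,\pi)$ be the event that some path $\sigma$ crossing $I$ satisfies the following:

- $\sigma$ shares no vertex with $\pi$;
- $|\sigma-\pi|\le\theta\rho_k^{2/3}$ on the $k$-grid;
- $w^\varepsilon(\sigma)\ge-k^{3/2}r^{1/3}$.

The constant $\theta$ is chosen in the next lemma.

**Lemma 2.6.** *There are $\theta,b_0\in(0,1)$ with the following property. Assume $\mathrm H(r,b_0)$. Let $f,\hat f:\mathbb Z\to\mathbb R\cup\{-\infty\}$ be deterministic. Suppose that $f(\pi(t_0))+w(\pi)+\hat f(\pi(t_1))$ is finite for a finite, nonempty set of paths, and let $\pi$ be the maximizer. Then*
$$
\mathbb P\big(\mathrm{Sl}_k(I,\pi)\big)\le Ck^{-16}.
$$

*Proof. Step 1: a negative mean.* For $\rho\ge1$ and $y\in\mathbb Z$, set
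$$
\zeta(y)=(-A)\vee\rho^{-1/3}\max\big\{L_{0,\rho}(x,x'):\ |x|,|x'-y|\le\theta\rho^{2/3}\big\}.
$$
We claim that for suitable $A,\theta,\rho_0$ and all $\rho\ge\rho_0$,
$$
\sup_y\mathbb E\zeta(y)\le-c,\qquad \sup_y\|\zeta(y)\|_{16}\le C.
$$
The moment bound follows from (2.2). So does the bound on the mean when $|y|\ge\Lambda\rho^{2/3}$ and $\Lambda$ is large. For $|y|\le\Lambda\rho^{2/3}$, use (P3), continuity of $\mathcal L$, and uniform integrability, with $A$ large and $\theta$ small.

Decrease $\theta$ so that $\theta\rho_0^{2/3}<1$, and take $\rho_0>1$. Disjoint paths have distinct positions, so the event is empty if $\rho_k<\rho_0$. We may therefore assume $\rho_k=r/k^3\ge\rho_0$.

*Step 2: conditioning on the geodesic.* Condition on $\pi$ and on its weights. The remaining weights are then conditioned on a decreasing event. By the Harris inequality, they are stochastically dominated by independent exponentials. The event $\mathrm{Sl}_k$ is increasing in these weights.

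We may therefore bound its probability in a fresh environment, with $\pi$ fixed and the disjointness requirement dropped. By (2.1), $\rho_k^{-1/3}w^\varepsilon(\sigma)$ is then at most a sum of $k^3$ independent variables. Each is a copy of some $\zeta(y)$ plus a copy of $\rho_k^{-1/3}D_{\rho_k}$. For small $b_0$, each has mean at most $-c/2$ and bounded sixteenth moment.

The event requires this sum to exceed $-k^{5/2}$. For large $k$, the Marcinkiewicz–Zygmund inequality bounds the probability by $Ck^{-24}$. ∎

## 3. Excursions from a fixed geodesic

Fix a quadruple, its geodesic $\pi$, and the event $\mathcal S$. A *block of scale $r$* is an interval of rows
$$
B=(\tau-16r,\ \tau+16r],\qquad r\text{ dyadic},\quad \tau\in r\mathbb Z,
$$
whose closure lies in the core.

**Definition 3.1 (Challengers).** A *challenger* in $B$ is a path $\sigma$ crossing $B$, with the same initial and final positions as $\pi|_B$, that visits the diagonal and satisfies $w^\varepsilon(\sigma)\ge w(\pi|_B)$. It is *separated* if it shares no vertex with $\pi$ in the rows $(\tau-2r,\tau+2r]$. Write $\mathcal E_B$ and $\mathcal E_B^{\rm sep}$ for the events that a challenger and a separated challenger exist.

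**Proposition 3.2 (Block estimate).** *There are absolute constants $C$ and $r_0$, with $r_0$ dyadic, such that the following holds. If $r_0\le r\le\lambda^{-3}$ and $\mathrm H(16r,b)$ holds with $b\le b_0$, then*
$$
\mathbb E\big[D(B);\ \mathcal S\cap\mathcal E_B\big]\le Cb\lambda^2r, \tag{3.1}
$$
$$
\mathbb E\big[D(B);\ \mathcal S\cap\mathcal E_B^{\rm sep}\big]\le Cb\lambda^2r\,\big(b+\lambda r^{1/3}\big). \tag{3.2}
$$

*Proof.* We prove (3.2) and indicate the omissions that give (3.1). Put
$$
t_\pm=\tau\pm16r,\qquad B_-=(t_-,\tau],\qquad B_+=(\tau,t_+],
$$
$$
I_-=(\tau-2r,\tau-r],\qquad I_+=(\tau+r,\tau+2r],\qquad y_k=\lfloor kr^{2/3}\rfloor .
$$

*Step 1: the level of a challenger.* Let $\mathcal R_-(k)$ be the event that
$$
Z(B_-,r)\le k,\qquad D(B_-)\le kbr^{1/3},\qquad \max_{|x|\le y_k}|h^\pm_{t_-}(x)-h^\pm_{t_-}(0)|\le2kr^{1/3}.
$$
Define $\mathcal R_+(k)$ in the same way with $B_+$ and $\hat h^\pm_{t_+}$. The drift over $y_k$ steps is at most $kr^{1/3}$, because $\lambda r^{1/3}\le1$. Lemma 2.2, Markov's inequality, and exponential bounds for random walks give
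$$
\mathbb P(\mathcal R_\pm(k)^{\rm c})\le Ck^{-16}. \tag{3.3}
$$

Fix a large dyadic constant $k_0$. The *level* of a separated challenger $\sigma$ is the least dyadic $k\ge k_0$ for which the following hold.

1. Both $\mathcal R_-(k)$ and $\mathcal R_+(k)$ occur.
2. $|\sigma|,|\pi|\le y_k$ throughout $[t_-,t_+]$.
3. Each of the $k$-grids of $I_-$ and $I_+$ contains a time at which $|\sigma-\pi|>\theta\rho_k^{2/3}$.

Almost surely the level is finite; condition 3 is automatic once $\rho_k=1$. For (3.1), omit condition 3.

In Steps 2–4 we work on $\mathcal S$ with a challenger of level $k$. Write $u=kr^{1/3}$ and $y=y_k$. Note that $D(B)\le2bu$.

*Step 2: an irregularity in one half.* Let $\mathsf T=L_{s_0,s_1}(x_0,x_1)$ and $\mathsf T_0=F_{t_-}(0)+\hat F_{t_+}(0)$. The comparison in $\mathcal S$ gives
$$
|F_{t_-}(x)-F_{t_-}(0)|\le2u,\qquad |\hat F_{t_+}(x)-\hat F_{t_+}(0)|\le 2u,\qquad |x|\le y\wedge W. \tag{3.4}
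$$
By (2.3), $\mathsf T\ge\mathsf T_0-2u$. If $\gamma$ is either $\sigma$ or $\pi|_B$, then
$$
\mathsf T\le F_{t_-}(\pi(t_-))+w^\varepsilon(\gamma)+\hat F_{t_+}(\pi(t_+))\le\mathsf T_0+4u+w^\varepsilon(\gamma).
$$
By (2.1) and (2.2), a subpath of $\gamma$ that crosses an interval within one half, with displacement $\Delta$, has perturbed weight at most $Cu-c\psi_r(\Delta)$. Any such subpath is one of at most four pieces of this kind forming $\gamma$. It follows that
$$
|\mathsf T-\mathsf T_0|\le Cu,\qquad w^\varepsilon(\text{subpath})\ge-Cu,\qquad \psi_r(\Delta)\le Cu. \tag{3.5}
$$
Thus $|\Delta|\le C(\sqrt k\,r^{2/3}+kr^{1/3})$, which is at most $kr^{2/3}/8$ if $k_0$ and $r_0$ are large. Since $\sigma$ visits the diagonal and has the same ends as $\pi|_B$, condition 2 also holds for $k/2$.

Suppose $k>k_0$. By minimality, condition 1 or 3 fails for $k/2$. We may take $k_0$ so large that $Ck\le(k/2)^{3/2}$ for the constant in (3.5). Then one of the four events
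$$
\mathcal R_\pm(k/2)^{\rm c},\qquad \mathrm{Sl}_{k/2}(I_\pm,\pi)
$$
occurs. Call it $\mathcal I$. For $k=k_0$, let $\mathcal I$ be the whole space. By (3.3) and Lemma 2.6, $\mathbb P(\mathcal I)\le Ck^{-16}$ in every case.

We treat the events with sign $+$; the others follow by exchanging past and future. Let $s$ be a time of the $k$-grid of $I_-$ given by condition 3. For (3.1), take $s=\tau-r$. In Steps 3 and 4 we assume $y\le\lambda^{-2}$, so that $y+\lambda^{-2}\le W$.

*Step 3: the cost of visiting the block.* Put $G=F_s+\hat F_{t_+}$. For $|x|\le W$, applying (2.3) on $(s,\tau]$ and on $B_+$ gives
$$
G(x)\le\mathsf T+2u+2\langle x\rangle_r .
$$
Applying (2.3) on $(t_-,s]$, together with (3.4) and (3.5), gives $G(\pm y)\ge\mathsf T-Cu$.

Now use the comparison in $\mathcal S$. For $0\le j\le c_0\lambda^{-2}$,
$$
\begin{aligned}
(h_s^-+\hat h^-_{t_+})(y+j)-(h_s^-+\hat h^-_{t_+})(y)&\le Cu+2\langle j\rangle_r,\\
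(h_s^++\hat h^+_{t_+})(-y-j)-(h_s^++\hat h^+_{t_+})(-y)&\le Cu+2\langle j\rangle_r .
\end{aligned}
$$
Let $V$ be the event that these inequalities hold. By Lemma 2.3, their left sides are independent copies of the walk in Lemma 2.5. Hence $\mathbb P(V)\le C(\lambda u)^2$.

Let $\mathcal O$ be generated by the weights outside the rows $(s,t_+]$ and by the initial data of the stationary profiles. Then $V\in\mathcal O$. If $\mathcal I$ is a slender event, Lemma 2.6 with $(f,\hat f)=(F_s,\hat F_{t_+})$ gives $\mathbb P(\mathcal I\mid\mathcal O)\le Ck^{-16}$.

If instead $\mathcal I=\mathcal R_+(k/2)^{\rm c}$, then $\mathcal I$ depends only on the weights in $B_+$ and on the increments of $\hat h^\pm_{t_+}$ in $[-y,y]$. By Lemma 2.3, it is independent of the pair consisting of $V$ and the increments of $h_s^\pm$. In both cases,
$$
\mathbb P(V\cap\mathcal I)\le C(\lambda u)^2k^{-16}. \tag{3.6}
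$$

*Step 4: the cost of a near tie.* Let $\mathcal N\in\mathcal O$ be the event that the increments of $h_s^-$ and $h_s^+$ differ somewhere in $[-y,y]$. It is independent of $V$ by Lemma 2.3. The argument for (3.6) therefore gives
$$
\mathbb P(V\cap\mathcal N\cap\mathcal I)\le C(\lambda u)^2k^{-16}\,\lambda\sqrt y. \tag{3.7}
$$

Suppose that $\mathcal N$ does not occur. Then $F_s-h_s^-$ is constant on $[-y,y]$. The function $F_s+\hat F_s$ attains its maximum $\mathsf T$ at $\pi(s)$. By (2.1) and the definition of a challenger, its value at $\sigma(s)$ is at least $\mathsf T-3bu$.

Partition $[-y,y]\cap\mathbb Z$ into consecutive cells of at most $\lceil\theta\rho_k^{2/3}/3\rceil$ sites, all but one of full size. Let $K$ and $K'$ be the cells containing $\pi(s)$ and $\sigma(s)$. By condition 3, the gap between them consists of at least $\max\{1,\theta\rho_k^{2/3}/3\}$ steps. Moreover, the following event occurs:
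$$
\mathcal T=\Big\{\big|\max_K(h_s^-+\hat F_s)-\max_{K'}(h_s^-+\hat F_s)\big|\le3bu\Big\}.
$$

Fix $K,K'$. Let $\pi'$ be the maximizing path across $(s,t_+]$ for the data $\hat f=\hat F_{t_+}$ and $f=h_s^-$ on $K$, with $f=-\infty$ elsewhere. In the situation considered, $\pi'$ coincides with $\pi$ on $(s,t_+]$. Let $\mathcal I'$ be $\mathcal I$ with $\pi$ replaced by $\pi'$. The proof of (3.6) applies to $\mathcal I'$ unchanged.

Now condition on the following:

- the weights after row $s$ and the backward profiles;
- the increments of $h_s^+$ to the left of $-y$;
- the increments of $h_s^-$ in $[-y,\infty)$ outside the gap.

This determines $V$ and $\mathcal I'$. The increments of $h_s^-$ in the gap remain i.i.d. Up to sign, the difference of maxima in $\mathcal T$ equals their sum plus a known constant. That sum has density at most $C\rho_k^{-1/3}$. Since $r\le k^3\rho_k$,
$$
\mathbb P(V\cap\mathcal I'\cap\mathcal T)\le C(\lambda u)^2k^{-16}\cdot k^2b. \tag{3.8}
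$$

*Step 5: summation over levels.* There are at most $Ck^3$ choices of $s$ and $Ck^6$ choices of $(K,K')$. By (3.7) and (3.8), the probability that $\mathcal S$ occurs with a separated challenger of level $k$ is at most
$$
C\lambda^2r^{2/3}\,k^{-3}\,\big(b+\lambda r^{1/3}\big).
$$
If $y>\lambda^{-2}$, then $\lambda r^{1/3}\ge k^{-1/2}$, and the same bound follows from $\mathbb P(\mathcal I)\le Ck^{-16}$ alone.

Multiply by $2kbr^{1/3}$ and sum over $k$ to obtain (3.2). For (3.1), omit Step 4 and use (3.6). ∎

## 4. The gain over all endpoints

### 4.1. Covering by finitely many geodesics

We use the following almost sure properties of $\mathcal L$.

**(G1)** Every pair of space–time points with distinct times is joined by a geodesic. It is unique when the pair is rational [9].

**(G2)** The restriction of any geodesic to a closed interval in the interior of its time interval is the unique geodesic between its endpoints [6, Theorem 1].

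**(G3)** Suppose that the endpoints of geodesics $\Gamma_n$ converge to a pair with distinct times. Then a subsequence converges uniformly to a geodesic $\Gamma$. If $\Gamma$ is the unique geodesic between its endpoints, then $\Gamma_n$ eventually agrees with $\Gamma$ on each compact interior time interval [10, Lemmas 3.1 and 3.3]; see also [5].

**Lemma 4.1 (Covering).** *For each $\eta\in(0,1/8)$ there is a finite set $\mathcal Q$ of quadruples with the following property. For every dyadic $\kappa\le\eta/400$ there are $b_1>0$ and $\ell_1$ such that, if $\ell\ge\ell_1$ is dyadic and $\mathrm H(\ell,b_1)$ holds, the event below has probability at least $1-\eta$.*

*For all $1\le i<j\le\ell$ with $j-i\ge4\eta\ell$, there is $\mathbf q\in\mathcal Q$ such that:*

1. *the time interval of $\pi_{\mathbf q}$ contains $[i+\frac23\eta\ell,\ j-\frac23\eta\ell]$;*
2. *the perturbed geodesic from $(i,i)$ to $(j,j)$ meets $\pi_{\mathbf q}$ in every interval of rows $(m\kappa\ell,(m+1)\kappa\ell]$, $m\in\mathbb Z$, contained in $[i+\eta\ell,\ j-\eta\ell]$.*

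*Proof. Step 1: covering in the limit.* Consider all geodesics $\Gamma$ of $\mathcal L$ from position $0$ at a time $a$ to position $0$ at a time $a'$, where $a,a'\in[0,1]$ and $a'-a\ge4\eta$. By (G3), this family is compact.

Approximate the points of $\Gamma$ at times $a+\eta/8$ and $a'-\eta/8$ by rational points. By (G2) and (G3), some geodesic with rational endpoints agrees with $\Gamma$ on $[a+\eta/4,a'-\eta/4]$. By the same two properties, every member of the family sufficiently close to $\Gamma$ agrees with that rational geodesic on $[a+\eta/3,a'-\eta/3]$.

Finitely many rational quadruples therefore cover the family. Choose a deterministic finite set $\mathcal Q$ such that, with probability at least $1-\eta/4$, every $\Gamma$ agrees on its interval $[a+\eta/2,a'-\eta/2]$ with a geodesic indexed by $\mathcal Q$.

*Step 2: choice of a grid.* Use (P2), (2.1), and (2.2) with $r=\ell$. For some $A=A(\eta,\mathcal Q)$, the following holds with probability at least $1-\eta/4$. All the perturbed geodesics in the statement, and all $\pi_{\mathbf q}$, have positions bounded by $A\ell^{2/3}$. Moreover, each subpath of these perturbed geodesics that crosses an interval of rows has perturbed weight at least $-A\ell^{1/3}$.

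Choose a dyadic $k$ with $k^{3/2}\kappa^{1/3}\ge A$. Apply Lemma 2.6 with $r=\kappa\ell$. If $k$ is large enough, then with probability at least $1-\eta/4$ none of the events
$$
\mathrm{Sl}_k\big((m\kappa\ell,(m+1)\kappa\ell],\ \pi_{\mathbf q}\big)
$$
occurs for an interval within the time range of $\pi_{\mathbf q}$.

On these two events, assertion 2 follows once the two paths are within $\theta\rho_k^{2/3}$ at all multiples of $\rho_k=\kappa\ell/k^3$ in $[i+\eta\ell,j-\eta\ell]$. After rescaling, this is a fixed tolerance at a fixed finite set of times.

*Step 3: closeness on the grid.* Suppose the lemma fails along sequences $\ell\to\infty$ and $b_1\to0$. By Skorokhod representation, we may assume that the convergence in (P3) is almost sure and that $\ell^{-1/3}D_\ell\to0$ almost surely. Work on the event of Step 1.

Suppose that for infinitely many $\ell$ the position bounds of Step 2 hold, but some pair $(i,j)$ has no $\mathbf q$ satisfying assertion 1 and the required closeness. Along a subsequence, the rescaled endpoints converge, and so do the grid positions of the perturbed geodesic.

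By (2.1), the unperturbed passage values through these positions sum to within $C_{\kappa,k}D_\ell$ of the optimum. The limiting positions therefore lie on one geodesic $\Gamma$ of $\mathcal L$. Choose $\mathbf q$ covering $\Gamma$. By the same argument and (G1), the grid positions of $\pi_{\mathbf q}$ have the same limits. This is a contradiction.

The failure probability is thus at most $3\eta/4+o(1)$, which proves the lemma. ∎

### 4.2. The first moment

**Proposition 4.2.** *For every $\delta>0$ there are $C_\delta,b_\delta,\ell_\delta>0$ with the following property. If $\varepsilon,b\le b_\delta$, $\ell\ge\ell_\delta$ is dyadic, and $\mathrm H(\ell,b)$ holds, then*
$$
\mathbb ED_\ell\le\ell^{1/3}\big[C_\delta(\varepsilon+b^2\log\ell)+\delta b\big].
$$

*Proof.* Fix a small $\eta$ and take $\mathcal Q$ from Lemma 4.1. By Lemma 2.4, choose $\mathsf w$ and $M$ so that all the events $\mathcal S_{\mathbf q}$ hold with probability at least $1-\eta$. Then choose a dyadic $\kappa\le\eta/400$ with
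$$
|\mathcal Q|M^3\kappa^{1/3}\le\eta .
$$
In particular, $\kappa\ell\le\lambda^{-3}$.

Let $\mathcal G$ be the intersection of the events $\mathcal S_{\mathbf q}$ with the event of Lemma 4.1. Let $D^*$ be the maximum of $D(I)$ over intervals $I\subset(0,\ell]$ with at most $5\eta\ell$ rows. Each such interval lies in one of $C/\eta$ fixed intervals of length at most $10\eta\ell$. Hence
$$
\mathbb ED^*\le C\eta^{1/3-1/16}\,b\ell^{1/3},\qquad \mathbb E[D_\ell;\mathcal G^{\rm c}]\le C\eta^{1/2}\,b\ell^{1/3}. \tag{4.1}
$$

*Step 1: decomposition into excursions.* Work on $\mathcal G$, and let $\gamma$ be the perturbed geodesic from $(i,i)$ to $(j,j)$. If $j-i<4\eta\ell$, its gain is at most $D^*$.

Otherwise, take $\pi=\pi_{\mathbf q}$ from Lemma 4.1. Let $\mathbf a,\mathbf b$ be the first and last common vertices of $\gamma$ and $\pi$ in the rows $[i+\eta\ell,j-\eta\ell]$. The gain is at most
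$$
2D^*+T^\varepsilon(\mathbf a,\mathbf b)-T(\mathbf a,\mathbf b).
$$
The last difference is a sum of two kinds of terms.

- Each common diagonal vertex $v$ contributes $\omega_v^\varepsilon-\omega_v$.
- Each excursion of $\gamma$ from $\pi$ contributes the perturbed weight of its interior vertices, minus the unperturbed weight of the vertices of $\pi$ that it replaces.

An excursion with positive contribution must visit the diagonal. Substituting it into $\pi$ gives a challenger in every block $B$ containing it, and its contribution is at most $D(B)$.

Suppose that its endpoints are $d\ge8r_0$ rows apart. Choose the dyadic $r$ with $8r\le d<16r$, and choose $\tau\in r\mathbb Z$ nearest to its middle row. Lemma 4.1 gives $r\le\kappa\ell$ and places the resulting block in the core. The challenger is separated, and distinct excursions give distinct blocks.

Assign each shorter excursion, and each common diagonal vertex, to the block of scale $r_0$ with the nearest center. For a common vertex, $\pi$ itself is a challenger. Each block receives at most $Cr_0$ terms.

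Consequently, $D_\ell\le2D^*+\sum_{\mathbf q\in\mathcal Q}X_{\mathbf q}$ on $\mathcal G$, where
$$
X_{\mathbf q}=Cr_0\sum_{B\text{ of scale }r_0}D(B)\mathbf 1_{\mathcal E_B}\ +\sum_{r_0\le r\le\kappa\ell}\ \sum_{B\text{ of scale }r}D(B)\mathbf 1_{\mathcal E_B^{\rm sep}} .
$$

*Step 2: summation over scales.* There are at most $\ell/r$ blocks of scale $r$. By Lemma 2.1, $\mathrm H(16r_0,C\varepsilon)$ holds. Apply (3.1) to the first sum with $C\varepsilon$ in place of $b$, and apply (3.2) to the second. This gives
$$
\begin{aligned}
\mathbb E[X_{\mathbf q};\mathcal S_{\mathbf q}]&\le C\lambda^2\ell\,\big[\varepsilon+b^2\log\ell+b\lambda(\kappa\ell)^{1/3}\big]\\
&=CM^2\ell^{1/3}\big[\varepsilon+b^2\log\ell+bM\kappa^{1/3}\big].
\end{aligned}
$$
Sum over $\mathcal Q$ and add (4.1). The total coefficient of $b\ell^{1/3}$ is at most $C\eta^{1/4}$, with $C$ absolute. It is below $\delta$ when $\eta$ is small. ∎

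### 4.3. Completion of the proofs

*Proof of Theorem 1.3.* By Lemma 2.1, $D_{K\ell}$ is at most a sum of $K$ independent copies of $D_\ell$. Rosenthal's inequality for nonnegative variables [16] gives an absolute constant $C_*$ such that
$$
\|D_{K\ell}\|_{16}\le C_*\big(K\,\mathbb ED_\ell+K^{1/16}\|D_\ell\|_{16}\big). \tag{4.2}
$$
Choose a dyadic $K\ge2$ with $C_*K^{1/16-1/3}\le1/4$. Then choose $\delta$ with $C_*K^{2/3}\delta\le1/8$. Fix a dyadic $N_0\ge K\ell_\delta$.

By Lemma 2.1, there is $C_1\ge16C_*K^{2/3}C_\delta$ such that $\mathrm H(N_0,b)$ holds with $b=C_1\varepsilon$. Put $c=C_1^{-2}$, and take $\varepsilon$ so small that $\varepsilon,b\le b_\delta$.

Suppose that $\mathrm H(N,b)$ holds for a dyadic $N$ with $N_0\le N\le e^{c/\varepsilon}$. Put $\ell=2N/K\le N$. Then $b^2\log\ell\le\varepsilon$, so Proposition 4.2 and (4.2) give
$$
\|D_{2N}\|_{16}\le(2N)^{1/3}\Big[C_*K^{2/3}(2C_\delta\varepsilon+\delta b)+\frac b4\Big]\le\frac b2(2N)^{1/3}\le bN^{1/3}.
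$$
Since $D_n$ increases with $n$, this proves $\mathrm H(2N,b)$. Induction completes the proof. ∎

*Proof of Theorem 1.2.* By subadditivity, the gain from $(1,1)$ to $(mn,mn)$ has mean at most $m\,\mathbb ED_n$. Let $m\to\infty$ in (1.1), where the convergence also holds in $L^1$. For $n=\lfloor e^{c/\varepsilon}\rfloor$, Theorem 1.3 gives
$$
\frac1{J(\varepsilon)}-4\le\frac{\mathbb ED_n}{n}\le C\varepsilon n^{-2/3}.
$$
The upper bound follows after decreasing $c$ and $\varepsilon_0$. ∎

*Proof of Corollary 1.4.* A compact set of rescaled times involves at most $An$ rows for some $A$. For large $n$, we have $An\le n^2\le e^{c/\varepsilon_n}$. By Theorem 1.3, the rescaled perturbed and unperturbed fields differ uniformly on this set by $O(\varepsilon_n)$ in $L^{16}$. Now apply (P3). ∎
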